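\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\LOCK}{\mathcal{LOCK}}

\begin{document}

\title{\Large The Bernoulli Graphing of a Regular Tree\\ Is Not a Limit of Finite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the question, raised by Hatami, Lov\'asz and Szegedy, of whether the Bernoulli graphing of the $d$-regular tree is a local-global limit of finite graphs. A positive answer would give graphs of large girth on which the local statistics of every coloring can be imitated by a local algorithm. Random regular graphs are known not to have this property when $d$ is large, but that result says nothing about other graphs.

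We show that the answer is negative for every $d\ge 3$. More generally, the Bernoulli graphing of an infinite unimodular vertex-transitive graph is a local-global limit of finite graphs if and only if the graph is amenable. This covers the Bernoulli action of every finitely generated non-amenable group.

The proof is based on the \emph{Overlap Gap Property (OGP)}. We design a coloring problem whose solutions are words of an error-correcting code and contain a description of that same code. Linear algebra solves the problem on every finite approximation of the graph, while an overlap gap prevents local algorithms from solving it even approximately. We also show that the characterization fails without transitivity.
\end{abstract}

\section{Introduction}
We consider the problem of approximating Bernoulli graphings by finite graphs. Color the vertices of a bounded degree graph and record the distribution of the colored ball of radius $r$ around a random vertex. As the coloring varies, this gives a set of distributions. A sequence of graphs converges \emph{local-globally} if these sets converge for every radius and every number of colors~\cite{BR},\cite{HLS}. The limit retains global parameters such as the independence ratio, the maximum cut and the minimum bisection.

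Some distributions are available on every $d$-regular graph of large girth, namely those produced by \emph{local algorithms}. Here the vertices receive independent random seeds and each vertex computes its color from the seeds near it. The \emph{Bernoulli graphing} of the $d$-regular tree $\T_d$ is the limit object which has these distributions, their limits, and no others. Hatami, Lov\'asz and Szegedy~\cite{HLS} raised the question of whether it is the limit of some sequence of finite graphs. Such a sequence would be the worst case among graphs of large girth for all locally defined optimization problems at once. For example, by the bound of Rahman and Vir\'ag~\cite{RV} on local algorithms, its independence ratio would be asymptotically $\log d/d$ for large $d$, and Shearer's bound~\cite{Shearer} for triangle-free graphs would be tight.

The first candidate, conjectured to work in an early version of~\cite{HLS}, was the random $d$-regular graph. Gamarnik and Sudan~\cite{GS} ruled it out for large $d$, by showing that local algorithms do not reach its independence ratio. The same argument is not available for an arbitrary graph of large girth, which is not known to contain independent sets larger than those found locally. Later Kun and Thom~\cite{KT} found graphings which are not local-global limits. Their examples come from direct products of a group with Kazhdan's property (T) and a group that is not locally embeddable into finite groups, and include the Bernoulli actions of such products. The refutation of the Aldous--Lyons conjecture~\cite{BCLV},\cite{BCV} gives graphings which are not even local limits. Neither obstruction applies to trees or to free groups. To our knowledge the question for $\T_d$ has remained open for every $d\ge3$.

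Our main result answers it in the negative, and determines the answer for all unimodular vertex-transitive graphs: the Bernoulli graphing is a local-global limit exactly when the graph is amenable. In particular, the conjecture about random regular graphs fails for every $d\ge 3$, including cubic graphs.

We use the \emph{Overlap Gap Property} (OGP). Gamarnik and Li~\cite{GL}, studying submatrices of a Gaussian matrix with a large average entry, observed that above a critical value the possible overlaps of two solutions form a disconnected set. They proposed this disconnectedness as a general cause of algorithmic hardness. For local algorithms the mechanism is the interpolation argument of~\cite{GS}: if the seeds are resampled gradually, the overlap between the old and the new output varies continuously and so cannot cross a gap. In these papers the problem is given, the instance is random, and the gap comes from a first moment computation. In our setting the graph is chosen by an adversary, but the problem is ours to choose. We therefore build a problem that has a gap by design and is solvable on every graph.

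Expander codes~\cite{Tanner},\cite{SS} are a natural starting point, since they have many codewords by a dimension count and distinct codewords are far apart. Related uses of linear codes appear in the work of Bartholdi and Kielak~\cite{BK} on cellular automata over non-amenable groups, and of Austin, Bowen and Shriver~\cite{ABS} on algebraic actions modeled on random sparse graphs. There is, however, a difficulty. To write down the checks of a code on an unlabeled graph one must first label the vertices. The labels are then part of the coloring, and an algorithm may vary the code together with the codeword, which destroys the gap. We deal with this by storing the labels inside the codeword that they define, in the spirit of the fixed-point tilings of~\cite{DRS}. For trees this restores the gap, and the whole proof takes about two pages.

A general transitive graph may have automorphisms which move only a small fraction of the vertices, and these turn any solution into a nearby solution. We show that, in the limit, nearby solutions always differ by an automorphism. We then find a second overlap gap, for the automorphisms themselves. Almost-automorphisms of expanders also play a central role in~\cite{KT}, and the combination of a continuous deformation with a spectral gap is familiar from the work of Popa~\cite{Popa}.

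The paper is organized as follows. Section~\ref{section:results} defines the coloring problem, states the results, and deduces the main theorem from the others. Section~\ref{section:lock} solves the problem on finite graphs. Section~\ref{section:OGP} establishes the OGP and completes the case of trees. Section~\ref{section:transitive} treats all transitive graphs. Section~\ref{section:example} shows that transitivity is needed, and Section~\ref{section:conclusions} lists some open questions.

We end the introduction with notation. Graphs are simple and have degrees at most a fixed $\Delta\ge2$. Each ordered pair $(u,v)$ of adjacent vertices carries a mark $m(u,v)$ from a fixed finite set, and isomorphisms preserve marks. Ordinary graphs have a single mark. In the Cayley diagram of a group, $(g,gs)$ is marked by the generator $s$. We write $u\sim v$ for adjacency, $B_r(u)$ for the ball of radius $r$ around $u$ (or the rooted graph it induces), and $[L]$ for $\{1,\ldots,L\}$.

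\section{Main Results}\label{section:results}
Throughout, $G=(V,E)$ is an infinite connected vertex-transitive graph of degree $\Delta$ with a root $o$. We assume that $G$ is \emph{unimodular}, that is,
\begin{align}\label{eq:MTP}
\sum_w M(o,w)=\sum_u M(u,o)
\end{align}
for every $\Aut(G)$-invariant $M:V\times V\to[0,\infty)$. This holds for regular trees and Cayley diagrams, and is necessary for $G$ to be a local limit of finite graphs. The graph is \emph{amenable} if it has finite vertex sets whose boundary is an arbitrarily small fraction of their size. If $G$ is not amenable, then the simple random walk operator $P_0$ has norm $\rho<1$ on $\ell^2(V)$. See~\cite{LP} for these facts.

For a finite graph $F$, let $Q_{r,q}(F)$ be the set of distributions of the colored $r$-ball around a uniformly random vertex, over all colorings of $F$ with $q$ colors. Now give the vertices of $G$ independent uniform seeds $\omega_v\in[0,1]$. A \emph{local algorithm} colors each vertex $u$ by a fixed measurable function of the isomorphism type of the seeded ball $B_t(u)$, for some constant $t$. Let $Q_{r,q}(G)$ be the closure of the set of distributions of the colored ball $B_r(o)$ obtained in this way. A sequence $F_n$ \emph{converges local-globally to the Bernoulli graphing of $G$} if $Q_{r,q}(F_n)\to Q_{r,q}(G)$ for all $r$ and $q$, in the Hausdorff metric induced by total variation. This agrees with the definition in~\cite{HLS}, because measurable factors of the seeds can be approximated by local algorithms.

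\begin{theorem}\label{theorem:main}
The Bernoulli graphing of $G$ is a local-global limit of finite graphs if and only if $G$ is amenable. If $G$ is not amenable, there exist $r,q$ and $\delta>0$ such that $Q_{r,q}(F)$ is at distance at least $\delta$ from $Q_{r,q}(G)$ for every finite graph $F$.
\end{theorem}

The amenable direction is known, and our contribution is the other one. Taking $G=\T_d$ answers the question of~\cite{HLS}. Taking $G$ to be a Cayley diagram shows that no sofic approximation of a finitely generated non-amenable group converges local-globally to its Bernoulli action.

We now describe the coloring problem. It has three parameters: an integer $k\ge1$, a real $a>0$ and an integer $R\ge 2k$. In any graph let $W(u,v)$ be the number of walks of length $k$ from $u$ to $v$, and put
\begin{align*}
N(u)=\{v\ne u:\ a<W(u,v)\le 2a\}\subset B_k(u).
\end{align*}
This relation is symmetric, and $N(u)$ is determined by $B_k(u)$. Let $D=|N(o)|$ in $G$. We only use parameters with $D\ge3$. Let $P$ be the operator on $\ell^2(V)$ which averages over $N(u)$, and let $\lambda$ be its norm.

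Set $L=\Delta^{2R+1}$. A \emph{record} is a triple $(\ell,\alpha,\sigma)$, where $\ell\in[L]$ is called the \emph{label}, $\alpha$ is a set of pairs consisting of a label and a mark, and $\sigma$ is a function from $[L]$ to $\{-1,0,1\}$. Fix a field $\K$ of prime order larger than the number of records, and identify the records with distinct elements of $\K$. Note that $\K$ has odd characteristic and that the labels $1,\ldots,L$ are distinct and nonzero in $\K$. A \emph{color} is a polynomial over $\K$ of degree at most $\lceil D/2\rceil$ whose value at $0$ is a record. Given a coloring $f=(f_u)$, we write $(\ell_u,\alpha_u,\sigma_u)$ for the record $f_u(0)$.

\begin{definition}
A coloring $f$ is \emph{valid at $u$} if the following conditions hold.
\begin{enumerate}
\item[(V1)] The vertices of $B_R(u)$ have distinct labels.
\item[(V2)] $\alpha_u=\{(\ell_v,m(u,v)):v\sim u\}$, and the support of $\sigma_u$ is $\{\ell_v:v\in N(u)\}$.
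\item[(V3)] $f_u(\ell_v)=\sigma_u(\ell_v)f_v(\ell_u)$ for every $v\in N(u)$.
\end{enumerate}
\end{definition}

Validity at $u$ depends only on the colored ball $B_R(u)$. Condition (V3) says that $f$ is a word of an expander code. The evaluation points and signs which define this code are read from $f$ itself. Despite this circularity, valid colorings of finite graphs can be found as follows.

\bigskip
\noindent\textbf{Locking algorithm ($\LOCK$)}
{\itshape

\noindent\textbf{Input}: A finite graph $F$.

\noindent\textbf{Label}: Choose labels $\ell_u\in[L]$ greedily, so that vertices within distance $2R$ get distinct labels.

\noindent\textbf{Orient}: Let $U$ be the set of vertices whose $k$-ball is isomorphic to that of $G$. Let $\mathcal E$ be the set of pairs $\{u,v\}\subset U$ with $v\in N(u)$. Orient $\mathcal E$ so that all out-degrees are at most $\lceil D/2\rceil$.

\noindent\textbf{Sign}: Choose signs $s_e$, $e\in\mathcal E$, for which the linear system (\ref{eq:system}) below is nonsingular.

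\noindent\textbf{Solve}: Form the records from the labels and signs, and solve (\ref{eq:system}).

\noindent\textbf{Output}: The resulting polynomials $f_u$.
}

\begin{theorem}\label{theorem:lock}
For every finite graph $F$, all steps of $\LOCK$ can be carried out in polynomial time, and the output is valid at every vertex whose $R$-ball is isomorphic to that of $G$.
\end{theorem}

Next we turn to local algorithms. A family of random variables $(Y_u)_{u\in V}$ is a \emph{local process} if it is an $\Aut(G)$-equivariant measurable function of the seeds and, for some constant $t$, each $Y_u$ depends only on the seeds in $B_t(u)$. The output of a local algorithm is a local process. One seed can encode several independent ones, and we use this freely.

\begin{theorem}\label{theorem:tree}
Let $G=\T_d$ with $d\ge3$, and take $k=16$, $a=1/2$, $R=32$ and $\epsilon=d^{-16}/100$.
\begin{enumerate}
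\item[(a)] If a pair of colorings $(f,f')$ is a local process, and each of them is valid at $o$ with probability at least $1-\epsilon$, then their overlap $\pr(f_o=f'_o)$ does not belong to $[5/6,11/12]$.
\item[(b)] No local coloring is valid at $o$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{theorem}

Part (a) is the OGP. For other graphs the overlap has to be measured differently, but the conclusion is the same.

\begin{theorem}\label{theorem:transitive}
If $G$ is not amenable, there exist parameters $k,a,R$ and $\epsilon>0$ such that no local coloring is valid at $o$ with probability at least $1-\epsilon$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Suppose $G$ is not amenable. Take the parameters from Theorem~\ref{theorem:transitive}, let $r=R$, and let $q$ be the number of colors. Every distribution in $Q_{r,q}(G)$ is supported on colorings of $B_R(o)$, and gives probability at most $1-\epsilon$ to validity at the root. Let $F$ be finite. If more than an $\epsilon/2$ fraction of its $R$-balls are not isomorphic to $B_R(o)$, then every element of $Q_{r,q}(F)$ is at distance at least $\epsilon/2$ from $Q_{r,q}(G)$. Otherwise the same is true of the element supplied by Theorem~\ref{theorem:lock}. So we may take $\delta=\epsilon/2$.

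Suppose $G$ is amenable. Finite induced subgraphs with vanishing boundary ratio converge locally to $G$. By~\cite{BLPS} and~\cite{Schramm} such a sequence is \emph{hyperfinite}: it can be cut into pieces of bounded size by deleting an arbitrarily small fraction of the edges. A locally convergent hyperfinite sequence whose orders tend to infinity converges local-globally to the Bernoulli graphing of its limit~\cite{HLS},\cite{Elek}.
\end{proof}

The definition of $Q_{r,q}(G)$ also makes sense when $(G,o)$ is a random rooted graph. One might expect Theorem~\ref{theorem:main} to extend to this case, with hyperfiniteness in place of amenability. It does not.

\begin{prop}\label{prop:example}
There is a sequence of marked $4$-regular graphs with girth tending to infinity which converges local-globally to the Bernoulli graphing of its local limit. This sequence is not hyperfinite.
\end{prop}

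\section{Analysis of the $\LOCK$ algorithm}\label{section:lock}
In this section we prove Theorem~\ref{theorem:lock}. We need the following fact, which we verify afterwards.

\begin{lemma}\label{lemma:signs}
For every square matrix $B$ over $\K$ one can find in polynomial time a diagonal matrix $S$ with diagonal entries $\pm1$ such that $I-SB$ is invertible.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theorem:lock}]
A ball of radius $2R$ has at most $L$ vertices, so the greedy labeling succeeds. The graph $(U,\mathcal E)$ has degrees at most $D$. Join its vertices of odd degree to an auxiliary vertex and orient each component along an Euler tour. This gives out-degrees at most $\lceil D/2\rceil$.

Introduce a parameter $b_u\in\K$ for each vertex of $F$, and an unknown $z_e\in\K$ for each oriented edge $e=(u,v)$ of $\mathcal E$. Let $f_u$ be the polynomial of degree at most the out-degree of $u$ which satisfies
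\begin{align*}
f_u(0)=b_u,\qquad f_u(\ell_v)=z_{(u,v)}\quad\text{for every edge $(u,v)$ leaving $u$}.
\end{align*}
It is well defined because these evaluation points are distinct. By Lagrange interpolation there are matrices $B$ and $C$, depending only on the labels and the orientation, such that $f_v(\ell_u)=(Bz+Cb)_e$ for $e=(u,v)$. With $S=\operatorname{diag}(s_e)$, the equations $f_u(\ell_v)=s_ef_v(\ell_u)$ therefore take the form
\begin{align}\label{eq:system}
(I-SB)z=SCb.
\end{align}
The matrix on the left does not involve $b$. Hence we can first choose the signs by Lemma~\ref{lemma:signs}, and then choose $b$ depending on them.

Define $\alpha_u$ by (V2). Set $\sigma_u(\ell_v)=s_{\{u,v\}}$ for $\{u,v\}\in\mathcal E$, and $\sigma_u=0$ elsewhere. Let $b_u$ be the record $(\ell_u,\alpha_u,\sigma_u)$ and solve (\ref{eq:system}). Since $s_e^2=1$, the equation in (V3) holds in both directions along every edge of $\mathcal E$. If $B_R(u)$ is isomorphic to $B_R(o)$, then $R\ge2k$ implies $B_k(u)\subset U$. Thus $\{u,v\}\in\mathcal E$ for all $v\in N(u)$, and $f$ is valid at $u$.
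\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:signs}]
The determinant of $I-SB$ is an affine function of each diagonal entry of $S$, and it equals $1$ at $S=0$. Replace the zero entries one at a time. At each step the current nonzero value is the average of the values at $+1$ and $-1$, so one of these two is nonzero.
\end{proof}

\section{The Overlap Gap Property}\label{section:OGP}
We state three lemmas, which hold for every $G$, and derive Theorem~\ref{theorem:tree} from them. Their proofs follow. For two colorings $f,f'$ of $G$ and an integer $t\ge0$, let
\begin{align*}
T_t=\{u\in V:\ f'_u\ne f_w\ \text{ for all } w\in B_t(u)\}.
\end{align*}
Thus $T_0$ is the set where the colorings disagree, and $T_t$ decreases with $t$. The first lemma is deterministic.

\begin{lemma}\label{lemma:decode}
Let $t+2k\le R$, and let $f$ and $f'$ be valid at every vertex of $B_{t+k}(u)$. If $|N(u)\cap T_t|<D/3$, then $f'_u=f_w$ for some $w\in B_{t+2k}(u)$. When $t=0$, this vertex also satisfies $|N(u)\cap N(w)|>2D/3$.
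\end{lemma}

The second is the well-known spectral gap of local processes, see~\cite{LN},\cite{BSV}.

\begin{lemma}\label{lemma:variance}
Let $Y$ be a bounded real local process, and let $K$ be an $\Aut(G)$-invariant operator of finite range on $\ell^2(V)$. Then $\Var((KY)_o)\le\|K\|^2\Var(Y_o)$.
\end{lemma}

For the third, let $f=f(\omega)$ be a local coloring, and let $\omega'$ and $\xi$ be two further independent families of seeds. For $s\in[0,1]$ put $\omega^s_v=\omega'_v$ if $\xi_v<s$, and $\omega^s_v=\omega_v$ otherwise. Let $f^s=f(\omega^s)$. Then $(f,f^s)$ is a local process, $f^s$ has the law of $f$, and $f^0=f$.

\begin{lemma}\label{lemma:interpolate}
The probability of any event that depends on $(f,f^s)$ at finitely many vertices is continuous in $s$. If $f$ is valid at $o$ with probability at least $1-\epsilon$, then $\pr(f^1_o=f_w)\le |B_R(o)|^{-1}+\epsilon$ for every vertex $w$.
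\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theorem:tree}]
In $\T_d$ we have $W(u,v)=1$ exactly when $u$ and $v$ are at distance $k$. So $N(u)$ is the sphere of radius $k$, with $(d-1)^k\le D\le d^k$ and $|B_k(o)|\le2D$. If $w\ne u$, every vertex of $N(u)\cap N(w)$ lies in the branch at $u$ containing $w$. Therefore
\begin{align}\label{eq:codegree}
|N(u)\cap N(w)|\le D/d\le D/3 .
\end{align}
To bound $\lambda$, fix an end of the tree, and let $h$ be the height function which decreases by one with each step towards it. For $0\le j\le k$, at most $(d-1)^{k-j}$ vertices $v\in N(u)$ are reached by $j$ steps towards the end followed by $k-j$ steps away from it, and they have $h(v)=h(u)+k-2j$. The Schur test with weights $(d-1)^{-h(v)/2}$ gives
\begin{align*}
\lambda\le (k+1)(d-1)^{-k/2}\le 17/256<1/12.
\end{align*}

(a) Let $Y$ be the indicator of $T_0$, and let $p=\E Y_o$. Let $\beta$ be the probability that $f$ or $f'$ is invalid somewhere in $B_k(o)$. Then $\beta\le4D\epsilon\le1/25$. Suppose both are valid there and $(PY)_o<1/3$. By (\ref{eq:codegree}), the vertex $w$ given by Lemma~\ref{lemma:decode} with $t=0$ must be $o$, so $Y_o=0$. Combining this with Lemma~\ref{lemma:variance} and the Cauchy--Schwarz inequality, we obtain
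\begin{align*}
\frac{p-\beta}{3}\le\E\left[Y_o(PY)_o\right]\le p^2+\lambda p\le p^2+\frac{p}{12}.
\end{align*}
Thus $3p(1/4-p)\le\beta\le1/25$. For $p\in[1/12,1/6]$ the left side is at least $1/24$, so $p$ is outside this interval.

(b) Suppose $f$ is such a coloring. By Lemma~\ref{lemma:interpolate}, the overlap $\pr(f_o=f^s_o)$ is continuous in $s$, equals $1$ at $s=0$, and is smaller than $5/6$ at $s=1$. This contradicts (a).
\end{proof}

We now prove the three lemmas.

\begin{proof}[Proof of Lemma~\ref{lemma:decode}]
We use primes for the records of $f'$. Let $v\in N(u)\setminus T_t$, and choose $\bar v\in B_t(v)$ with $f_{\bar v}=f'_v$. Equal polynomials have equal records, so $\ell_{\bar v}=\ell'_v$ and $\sigma_{\bar v}=\sigma'_v$. Both $v$ and $\bar v$ lie in $B_{t+k}(u)$.

By (V2) for $f'$ at $v$, we have $\sigma'_v(\ell'_u)\ne0$. By (V2) for $f$ at $\bar v$, there is then a vertex $w\in N(\bar v)$ with $\ell_w=\ell'_u$. It lies in $B_{t+2k}(u)\subset B_R(u)$. By (V1) for $f$ at $u$, it is the same vertex for every choice of $v$. Applying (V3) for $f$ at $\bar v$ and for $f'$ at $v$, we get
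\begin{align*}
f_w(\ell'_v)=f_w(\ell_{\bar v})=\sigma_{\bar v}(\ell_w)f_{\bar v}(\ell_w)=\sigma'_v(\ell'_u)f'_v(\ell'_u)=f'_u(\ell'_v).
\end{align*}
The points $\ell'_v$ are distinct by (V1) for $f'$ at $u$, and there are more than $2D/3\ge\lceil D/2\rceil$ of them. Hence $f_w=f'_u$. When $t=0$ we have $\bar v=v$, so every such $v$ belongs to $N(w)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:variance}]
Let $Y_u=\sum_JY_{u,J}$ be the Hoeffding decomposition of $Y_u$ with respect to the seeds, where $J$ ranges over finite subsets of $V$. Its terms are orthogonal. Apply (\ref{eq:MTP}) to $M(u,w)=\sum_{J\ni w}|J|^{-1}\E Y_{u,J}^2$. This gives
\begin{align*}
\Var(Y_o)=\sum_{J\ni o}\frac{1}{|J|}\,\E\|Y_{\cdot,J}\|_{\ell^2(V)}^2 .
\end{align*}
The same identity holds for the local process $KY$, whose components are $(KY)_{\cdot,J}=KY_{\cdot,J}$. Comparing the two sums term by term proves the lemma.
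\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:interpolate}]
Such an event depends on finitely many seeds, so its probability is a polynomial in $s$. When $f$ is valid at $o$, any fixed color $c$ appears at most once in $B_R(o)$. By transitivity, $|B_R(o)|\,\pr(f_o=c)\le1+\epsilon|B_R(o)|$. The second claim follows because $f^1$ is independent of $f$.
\end{proof}

\section{Analysis of local algorithms on transitive graphs}\label{section:transitive}
In this section $G$ is not amenable, so $\rho<1$.

\subsection{Preliminary results}
We first choose $k$ and $a$. The argument is that of Thom~\cite{Thom}.

\begin{lemma}\label{lemma:parameters}
There exist $k$ and $a$ for which $\lambda\le1/6$ and $D\ge3$.
\end{lemma}

\begin{proof}
The nonzero values of $W$ are covered by $J\le2+k\log_2\Delta$ intervals of the form $(a,2a]$. For large $k$ we have $\sum_{v\ne o}W(o,v)\ge\Delta^k(1-\rho^k)\ge\Delta^k/2$. Hence one of the intervals satisfies $2aD\ge\Delta^k/(2J)$. For $v\in N(u)$ it follows that
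\begin{align*}
P(u,v)=1/D\le4Ja\Delta^{-k}\le4JP_0^k(u,v).
\end{align*}
Thus $\lambda\le4J\rho^k\le1/6$ when $k$ is large. Finally, $\lambda\ge\|P\mathbf 1_{\{o\}}\|=D^{-1/2}$ gives $D\ge36$.
\end{proof}

We fix these values of $k$ and $a$. A \emph{local map} is a random map $\pi:V\to V$ such that $\pi(u)$ is a measurable function of the seeds within a fixed distance of $u$, and moving the seeds by any $g\in\Aut(G)$ replaces $\pi$ by $g\pi g^{-1}$. A \emph{limit automorphism} is a random element $\gamma$ of $\Aut(G)$ whose law is a weak limit of laws of local maps. Here $V$ is discrete and $V^V$ has the product topology. The law of $\gamma$ is invariant under conjugation. The next lemma shows that the spectral gap survives in the limit.

\begin{lemma}\label{lemma:poincare}
Let $\gamma_1,\ldots,\gamma_m$ be independent limit automorphisms, and let $(\mathcal A_u)_{u\in V}$ be an equivariant family of events determined by them. Then
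\begin{align*}
\frac1\Delta\sum_{v\sim o}\pr(\mathcal A_o\triangle\mathcal A_v)\ge2(1-\rho)\,\pr(\mathcal A_o)\left(1-\pr(\mathcal A_o)\right).
\end{align*}
In particular, an event invariant under simultaneous conjugation has probability $0$ or $1$.
\end{lemma}

\begin{proof}
For a bounded local process $Y$, Lemma~\ref{lemma:variance} gives
\begin{align}\label{eq:poincare}
\frac1\Delta\sum_{v\sim o}\E(Y_o-Y_v)^2=2\Var(Y_o)-2\operatorname{Cov}\left(Y_o,(P_0Y)_o\right)\ge2(1-\rho)\Var(Y_o).
\end{align}
Fix $t$. Let $Y_u$ be the conditional probability of $\mathcal A_u$ given the restrictions of $\gamma_1,\ldots,\gamma_m$ to $B_t(u)$, and set it to $0$ on restrictions of probability zero. This defines an equivariant family of bounded continuous functions on $(V^V)^m$. Evaluated at independent local maps which approximate $\gamma_1,\ldots,\gamma_m$, it is a local process and satisfies (\ref{eq:poincare}). By weak convergence it also satisfies (\ref{eq:poincare}) when evaluated at $\gamma_1,\ldots,\gamma_m$. As $t\to\infty$, $Y_u$ converges in $L^2$ to the indicator of $\mathcal A_u$, and the lemma follows.
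\end{proof}

\subsection{An overlap gap for automorphisms}
The probability that a limit automorphism moves the root need not have a gap. For instance, if the vertices come in pairs with identical neighborhoods, one may swap each pair independently with any given probability. In this example the right test is whether the pair containing $o$ is preserved. We show that a suitable test set always exists, provided it is allowed to be random.

\begin{prop}\label{prop:gap}
For every $\theta\in(0,1)$ there is a random finite set $A\subset V$ containing $o$ such that $\pr(\gamma A\ne A)\ne\theta$ for every limit automorphism $\gamma$ independent of $A$.
\end{prop}

\begin{proof}
Call a random subgroup $H$ of $\Aut(G)$ \emph{admissible} if it is generated by finitely many independent limit automorphisms and almost surely has finite orbits. The trivial group is admissible. Since $G$ is connected and locally finite, all orbits are finite as soon as one of them is.

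For $u\sim v$ let $n_H(u,v)\in[\Delta]$ be the size of the orbit of $v$ under the stabilizer of $u$ in $H$. Counting the orbit of the ordered pair $(u,v)$ in two ways gives
\begin{align}\label{eq:orbits}
|Hu|\,n_H(u,v)=|Hv|\,n_H(v,u).
\end{align}
Define
\begin{align*}
\psi(H)=\sum_{v\sim o}\E\left[n_H(o,v)+n_H(v,o)\right]\le2\Delta^2,\qquad \eta=2(1-\rho)\theta(1-\theta).
\end{align*}
Choose an admissible $H$ such that $\psi(H')<\psi(H)+\eta$ for all admissible $H'$, and let $A=Ho$.

Suppose that $\pr(\gamma A\ne A)=\theta$. This probability depends only on the laws of $\gamma$ and $A$, so we may take $\gamma$ independent of the generators of $H$. Let $H'=\langle H,\gamma\rangle$, and let $\mathcal A_u$ be the event $H'u\ne Hu$. Then $\mathcal A_o$ is the event $\gamma A\ne A$. Since $\theta<1$, the orbits of $H'$ are finite with positive probability. By Lemma~\ref{lemma:poincare} they are finite almost surely, so $H'$ is admissible.

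The quantities $n_{H'}-n_H$ are nonnegative integers, and $\psi(H')-\psi(H)<\eta$. Hence, with probability greater than $1-\eta$, we have $n_{H'}(o,v)=n_H(o,v)$ and $n_{H'}(v,o)=n_H(v,o)$ for all $v\sim o$. On this event, (\ref{eq:orbits}) for $H$ and $H'$ yields
\begin{align*}
\frac{|H'o|}{|Ho|}=\frac{|H'v|}{|Hv|}\qquad\text{for all } v\sim o,
\end{align*}
so $\mathcal A_v$ occurs exactly when $\mathcal A_o$ does. Thus $\pr(\mathcal A_o\triangle\mathcal A_v)<\eta$ for all $v\sim o$, which contradicts Lemma~\ref{lemma:poincare}.
\end{proof}

\subsection{Extracting an automorphism. Proof of Theorem~\ref{theorem:transitive}}
Let $A$ be given by Proposition~\ref{prop:gap} with $\theta=1/100$. Choose $t_0$ so that $\pr(A\not\subset B_{t_0}(o))\le1/100$. Suppose the theorem is false. Then for every $R\ge2k$, the problem with parameters $k,a,R$ has a local coloring $f$ which is invalid at $o$ with probability at most $1/(R|B_R(o)|)$. We suppress the dependence of $f$ on $R$. We will use these colorings to construct a limit automorphism forbidden by Proposition~\ref{prop:gap}.

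\medskip\noindent\emph{Stopping the interpolation.}
Take $A$ independent of the seeds, and let
\begin{align*}
\varphi(s)=\pr\left(\{f^s_v:v\in A\}\not\subset\{f_v:v\in A\}\right).
\end{align*}
By Lemma~\ref{lemma:interpolate} and dominated convergence, $\varphi$ is continuous. Also $\varphi(0)=0$, and by the same lemma
\begin{align*}
\varphi(1)\ge1-\frac1{100}-\frac{2|B_{t_0}(o)|}{|B_R(o)|}>\theta
\end{align*}
for large $R$. Choose $s$ with $\varphi(s)=\theta$, and put $f'=f^s$ and $p_t=\pr(o\in T_t)$. Since $o\in A$, we have $p_t\le\theta+1/100=1/50$ for all $t\ge t_0$.

\medskip\noindent\emph{Matching the colors.}
With probability at least $1-2/R$, both $f$ and $f'$ are valid throughout $B_R(o)$. Let $t_0\le t\le R-2k$, and let $Y$ be the indicator of $T_t$. Lemma~\ref{lemma:decode}, Markov's inequality for $(PY)_o^2$ and Lemma~\ref{lemma:variance} give
\begin{align*}
p_{t+2k}\le\pr\left((PY)_o\ge\frac13\right)+\frac2R\le9\left(p_t^2+\lambda^2p_t\right)+\frac2R\le\frac{p_t}{2}+\frac2R.
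\end{align*}
Iterating,
\begin{align}\label{eq:tail}
p_{t_0+2kj}\le2^{-j}+\frac4R\qquad\text{whenever } t_0+2kj\le R.
\end{align}
Define a local map $\pi_R$ as follows. If there is exactly one $w\in B_R(u)$ with $f_w=f'_u$, let $\pi_R(u)=w$. Otherwise let $\pi_R(u)=u$. If $f$ is valid at $u$ and $u\notin T_t$ for some $t\le R$, then (V1) shows that the first case applies and that $\pi_R(u)\in B_t(u)$. By (\ref{eq:tail}) and transitivity, $\pi_R(u)$ is tight for each $u$ as $R\to\infty$. Hence $\pi_R$ converges in law, along a subsequence, to a random map $\gamma:V\to V$.

\medskip\noindent\emph{The limit is an automorphism.}
Fix $r$. By (\ref{eq:tail}), the following event $\mathcal B_r$ has probability tending to $1$ as $R\to\infty$: both colorings are valid throughout $B_R(o)$, and every $u\in B_r(o)$ satisfies
\begin{align*}
f_{\pi_R(u)}=f'_u\qquad\text{and}\qquad\pi_R(u)\in B_{R-1}(o).
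\end{align*}
Suppose $R\ge r$ and $\mathcal B_r$ occurs. The labels $\ell'_u$ on $B_r(o)$ are distinct, so $\pi_R$ is injective there. Let $u\sim v$ in $B_r(o)$. The pair $(\ell'_v,m(u,v))$ belongs to $\alpha'_u=\alpha_{\pi_R(u)}$. By (V2), $\pi_R(u)$ has a neighbor $w$ with $\ell_w=\ell'_v$ and $m(\pi_R(u),w)=m(u,v)$. The vertices $w$ and $\pi_R(v)$ lie in $B_R(o)$ and have the same label under $f$, so they coincide.

These properties involve finitely many coordinates, so they pass to the limit. Thus $\gamma$ is almost surely injective, and it sends edges to edges with the same marks. As $G$ is regular, $\gamma$ maps the neighbors of $u$ onto the neighbors of $\gamma u$. As $G$ is connected, $\gamma$ is onto. Therefore $\gamma$ is a limit automorphism.

\medskip\noindent\emph{The limit lies in the gap.}
Fix a finite set $A_0\subset B_r(o)$. On $\mathcal B_r$ the colors of $f$ in $B_R(o)$ are distinct. So on this event $\{f'_v:v\in A_0\}\subset\{f_v:v\in A_0\}$ holds if and only if $\pi_R(A_0)\subset A_0$. Along the subsequence, the probability of the latter tends to $\pr(\gamma A_0\subset A_0)=\pr(\gamma A_0=A_0)$. Average over $A_0$ with the law of $A$, using dominated convergence. Since $\varphi(s)=\theta$ for every large $R$, we obtain $\pr(\gamma A\ne A)=\theta$ for $\gamma$ independent of $A$. This contradicts Proposition~\ref{prop:gap} and completes the proof of Theorem~\ref{theorem:transitive}. \qed

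\section{A non-transitive example}\label{section:example}
In this section we prove Proposition~\ref{prop:example}. We build a tower of covers whose marks allow a local algorithm to recover the projection to every earlier level.

The free group on two generators is residually finite. So it has finite quotients $\Lambda_1,\Lambda_2,\ldots$, each a quotient of the next, whose Cayley diagrams $F_j$ are $4$-regular with girth greater than $2j+1$. Let $t_j$ be the diameter of $F_j$. Passing to a subsequence, we may assume that
\begin{align}\label{eq:growth}
|\Lambda_{j+1}|\ge3|\Lambda_j|\qquad\text{and}\qquad 4^{t_j+j+1}\sum_{i>j}|\Lambda_i|^{-1}\le1/j.
\end{align}
Give the vertices of $F_j$ bits $b_j$, stored in the marks of their outgoing edges. Let $b_1$ be the indicator of the identity. Let $b_{j+1}$ be the lift of $b_j$, with the bit at the identity reversed.

No nontrivial left translation preserves $b_j$. This is clear for $j=1$. For $j>1$, translations permute the fibers over $\Lambda_{j-1}$, and the identity is the only vertex whose bit is in the minority of its fiber. Consequently a vertex $x$ of $F_j$ is determined by the bits $b_j(xw)$, where $w$ ranges over words of length at most $t_j$.

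Let $i>j$. By (\ref{eq:growth}), for all but a $1/j$ fraction of the vertices $x$ of $F_i$, the bits $b_i$ agree with the lift of $b_j$ throughout $B_{t_j+j}(x)$. It follows that the sequence converges locally to a random marked tree $G_\infty$. Now take any $q$-coloring of $F_j$. By the previous paragraph it is a function of the bits $b_j(xw)$, $|w|\le t_j$. Extend this function arbitrarily to all bit patterns and use it as a local algorithm, which ignores the seeds. For $r\le j$, its output on $F_i$ reproduces the distribution of the colored $r$-balls of $F_j$ within $1/j$. Letting $i\to\infty$, we see that $Q_{r,q}(F_j)$ lies within $1/j$ of $Q_{r,q}(G_\infty)$.

Conversely, run any fixed local algorithm on $F_j$. The frequency of each colored $r$-ball has variance $O(1/|\Lambda_j|)$, and its mean converges to the corresponding probability on $G_\infty$. So every element of the compact set $Q_{r,q}(G_\infty)$ is a limit of elements of $Q_{r,q}(F_j)$. This proves the local-global convergence. Finally, connected subgraphs of $F_j$ of bounded size are trees when $j$ is large. Cutting $F_j$ into such pieces requires deleting at least half of its edges, so the sequence is not hyperfinite. \qed

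\section{Conclusions and Open Questions}\label{section:conclusions}
We have shown that every finite approximation of a non-amenable transitive graph has colorings which local algorithms cannot imitate. The problem which exhibits this was built for the purpose, and it would be very interesting to replace it by a classical one. For large $d$, does every $d$-regular graph of large girth have an independent set of density exceeding, by a fixed amount, the best density of a local algorithm? Our result excludes one way of showing that Shearer's bound is tight, but it does not improve that bound.

Theorem~\ref{theorem:main} and Proposition~\ref{prop:example} leave open which unimodular \emph{random} graphs have a Bernoulli graphing that is a local-global limit. Supercritical Galton--Watson trees are the natural next case. There the graph has randomness of its own, which an algorithm could use in place of the seeds.

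Finally, the distributions which can be approximated on all $d$-regular graphs of large girth contain those of local algorithms. Are the two classes different? Our coloring problem is the same for all graphs, but the distribution of its solution may depend on the graph.

\end{document}
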